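\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\setlist[enumerate]{label=(\roman*)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\hat 1}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\Des}{Des}

\title{The generalized Baues problem for three-dimensional fans}
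\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{2020 \emph{Mathematics Subject Classification.} 52B70 (primary), 14M25, 14E30, 05E45 (secondary)}
\footnotetext{\emph{Key words and phrases.} Baues poset, secondary fan, non-projective toric threefold, flip}}

\begin{abstract}
The generalized Baues problem, in its strong form, asks whether the poset of proper subdivisions of a vector configuration deformation retracts onto the subposet of regular ones. We show that the answer is positive for every configuration of rank three, with no assumption of general position or acyclicity. We also determine the homotopy type of the poset of proper refinements of an arbitrary three-dimensional subdivision. As applications, we prove that (i) the complete toric threefolds with a fixed set of rays, projective or not, index the cells of a contractible complex, so that all relations among their flips are generated by squares and pentagons, and (ii) the smooth members of a toric $K$-equivalence class of threefolds are the vertices of a $\mathrm{CAT}(0)$ cube complex.
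\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:introduction}

A polyhedral subdivision of a finite configuration of vectors is called \emph{regular} if it is induced by a convex piecewise linear function. Regular subdivisions are organized by the secondary fan \cite{GKZ,BGS}, and for complete rational fans, regularity amounts to projectivity of the toric variety. There is no such description of the poset of all subdivisions. The \emph{generalized Baues problem} of Billera, Kapranov and Sturmfels \cite{BS,BKS} asks whether the non-regular subdivisions nevertheless leave the topology unchanged. For a point configuration, the weak form asks whether the poset of proper subdivisions is a homotopy sphere of the expected dimension, and the strong form asks whether it deformation retracts onto its regular part; see Reiner's survey \cite{Rei}. The strong form makes sense verbatim for all vector configurations, including those whose subdivisions are complete fans.

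The weak form was proved by Edelman and Reiner \cite{ER} for planar point sets in general position, and by Rambau and Santos \cite{RS} for cyclic polytopes. The answer is negative for general projections of polytopes \cite{RZ}, and Santos found a point set in $\R^6$ whose poset of proper subdivisions is disconnected \cite{San}. For complete fans, the question of connectivity is closely related to a conjecture of Fujino and Sato \cite{FS}, which predicts that a complete $\mathbb Q$-factorial toric variety becomes projective after finitely many flips, flops and anti-flips. Its three-dimensional case was recently proved in \cite{Proj}, where it is shown that any two complete simplicial rational fans in $\R^3$ with the same rays are connected by such moves.

In this paper, we settle the strong form of the problem in rank three. This covers planar point sets in any position as well as complete three-dimensional fans. For the latter, it strengthens connectivity to contractibility.

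In the statements below, $A=(a_1,\dots,a_n)$ is a list of vectors spanning $\R^3$, in which zero, repeated and parallel vectors are allowed. It is \emph{acyclic} if some linear function is positive on every $a_i$, so acyclic configurations correspond to planar point configurations. A subdivision is a pair $S=(\Sigma,V)$ consisting of a fan and the set $V\subseteq[n]$ of indices that it uses (Definition~\ref{def:subdivision}). We write $\Omega_{<S}$ for the poset of proper refinements of $S$, and $\one$ for the trivial subdivision of $A$.

\begin{theorem}[Theorem~\ref{thm:baues}]\label{thm:A}
For every vector configuration $A$ of rank three, the poset $\Omega_{<\one}$ of proper subdivisions deformation retracts onto the subposet of proper regular subdivisions. It is homotopy equivalent to the sphere $\mathbb S^{n-4}$ if $A$ is acyclic, and it is contractible otherwise.
\end{theorem}

The same method describes the refinements of any subdivision, regular or not. We call $S=(\Sigma,V)$ \emph{pointed} if the cones of $\Sigma$ are strongly convex and $a_i\neq0$ for all $i\in V$. In that case we set
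\[
d(S):=|V|-|\Sigma(1)|+\sum_{\sigma\in\Sigma(3)}\bigl(|\sigma(1)|-3\bigr).
\]

\begin{theorem}[Theorem~\ref{thm:intervals}]\label{thm:B}
If $S$ is pointed, then $\Omega_{<S}$ is homotopy equivalent to $\mathbb S^{d(S)-1}$. If $S$ is not pointed, then $\Omega_{<S}$ is contractible.
\end{theorem}

Our third result concerns the birational geometry of toric threefolds that need not be projective.

\begin{theorem}[Theorem~\ref{thm:toric}, Corollaries~\ref{cor:relations} and~\ref{cor:cat0}]\label{thm:C}
Let $X_0$ be a complete toric threefold.
\begin{enumerate}
\item The complete toric threefolds with the same rays as $X_0$ index the cells of a contractible regular CW complex, each cell being a product of associahedra. In particular, every relation among toric flips, flops and anti-flips of the $\mathbb Q$-factorial ones is a consequence of squares and pentagons.
\item If $X_0$ is $\mathbb Q$-Gorenstein, then the members that are $K$-equivalent to $X_0$ form a contractible subcomplex. If $X_0$ is smooth, this subcomplex is a $\mathrm{CAT}(0)$ cube complex whose edges are Atiyah flops.
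\end{enumerate}
\end{theorem}

The non-projective models are essential here: a relation among projective threefolds may break up into squares only after one passes through a non-projective threefold (Example~\ref{ex:oda}).

The proofs use heights close to $\|a_i\|$, so that the rescaled vectors lie almost on the unit sphere and a plane separates each of them from those on other rays. This is the spherical form of the Delaunay lifting behind Lawson's flip algorithm \cite{Law}. For three-dimensional fans, the same perturbed heights and tangent planes appear in work of Ito, Zeng and Zeng \cite[proof of Proposition 5.1]{IZZ}. The main geometric step (Proposition~\ref{prop:merging}) is that \emph{any} set of concave walls of a triangulation can be erased at once, and the result is again a fan. This partitions the pointed subdivisions into Boolean intervals, which we attach in order of height. Lubiw, Mas\'arov\'a and Wagner \cite{LMW} used Delaunay flips in a similar spirit to shell the complex of non-crossing graphs on a planar point set in general position.

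Section~\ref{sec:preliminaries} fixes conventions and collects the facts that we cite. Section~\ref{sec:merging} constructs the partition into Boolean intervals, and Section~\ref{sec:criterion} turns it into a criterion for contractibility. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:baues}, and Theorem~\ref{thm:C} in Section~\ref{sec:toric}.

\paragraph{AI usage disclosure} This paper was written by an AI system. None of the proofs relies on a computer calculation.

\section{Preliminaries}\label{sec:preliminaries}

We fix a list $A=(a_1,\dots,a_n)$ of vectors spanning $\R^3$. Our general references are \cite{DRS} for subdivisions, \cite{Bj95} for the topology of posets, and \cite{CLS} for toric varieties.

\subsection{Fans and subdivisions}

A \emph{fan} is a finite nonempty set $\Sigma$ of polyhedral cones in $\R^3$ that is closed under taking faces and in which any two cones meet in a common face. We always require the maximal cones to be three-dimensional, but cones may contain lines and need not be rational. We write $|\Sigma|$ for the support, $\Sigma(k)$ for the set of $k$-dimensional cones, and $\sigma(1)$ for the set of rays of a strongly convex cone $\sigma$. A \emph{wall} is a two-dimensional cone that is a face of two maximal cones.

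\begin{definition}\label{def:subdivision}
A \emph{subdivision} is a pair $S=(\Sigma,V)$, where $\Sigma$ is a fan and $V\subseteq\{i\mid a_i\in|\Sigma|\}$, such that every $\sigma\in\Sigma$ is generated by the vectors indexed by its \emph{cell}
\[
V_\sigma:=\{i\in V\mid a_i\in\sigma\}.
\]
We write $V(S):=V$ and $|S|:=|\Sigma|$. We say that $R$ \emph{refines} $S$, and write $R\le S$, if $|R|=|S|$, every cone of $R$ lies in a cone of $S$, and $V(R)\subseteq V(S)$. A \emph{triangulation} is a subdivision whose cells are linearly independent.
\end{definition}

The \emph{trivial subdivision} $\one$ consists of the faces of $\cone(A)$ together with $V=[n]$. Its refinements are the subdivisions of $A$ in the usual sense \cite[\S2.5]{DRS}. We denote by $\Omega_{\le S}$ the poset of refinements of $S$, and by $\Omega^{\pt}_{\le S}$ the subposet of pointed ones. Triangulations are pointed and have no proper refinements. Every refinement of a pointed subdivision is pointed, and $\one$ is pointed exactly when $A$ is acyclic.

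For $x\in|S|$, choose a cone $\sigma$ of $S$ containing $x$ and put
\[
\Lambda_S(x):=\Bigl\{\lambda\in\R^n_{\ge0}\Bigm|\operatorname{supp}\lambda\subseteq V_\sigma,\ \sum_i\lambda_ia_i=x\Bigr\}.
\]
This set does not depend on $\sigma$, because a nonnegative combination that lies in a face of $\sigma$ involves only vectors of that face. If $R\le S$, then $\Lambda_R(x)\subseteq\Lambda_S(x)$. For a triangulation $T$, the set $\Lambda_T(x)$ is a single point $\lambda_T(x)$, and the cells of $T$ are the supports of these points.

\subsection{Regular subdivisions}

A height vector $h\in\R^n$ is \emph{admissible} on $I\subseteq[n]$ if some linear function $\ell$ satisfies $\ell(a_i)\le h_i$ for all $i\in I$. As $\ell$ ranges over such functions, the sets $\{i\in I\mid\ell(a_i)=h_i\}$ are the cells of a subdivision of $(a_i)_{i\in I}$, said to be \emph{induced} by $h$. A subdivision of $A$ is \emph{regular} if it is induced by a height vector admissible on $[n]$. A superscript $\reg$ denotes the subposet of regular subdivisions.

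\begin{theorem}[{\cite{GKZ,BGS}; see \cite[Chapter 5]{DRS}}]\label{thm:secondary}
Consider the convex cone of height vectors admissible on $[n]$, modulo restrictions of linear functions. The heights inducing a given regular subdivision form the relative interior of a strongly convex polyhedral cone. These cones fit together face to face, and inclusion of cones is opposite to refinement, with $\{0\}$ corresponding to $\one$. If $A$ is acyclic, then $\Omega^{\reg}_{\le\one}$ is isomorphic to the poset of nonempty faces of a polytope of dimension $n-3$, the secondary polytope.
\end{theorem}

We call $h$ \emph{generic} if $\sum_i\mu_ih_i\ne0$ for every nonzero relation $\sum_i\mu_ia_i=0$ of minimal support. Then any set of indices on which $h$ agrees with a linear function is linearly independent. We recall the standard construction of regular refinements.

\begin{lemma}\label{lem:refinement}
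Let $S$ be a subdivision, and let $h$ be generic and admissible on every cell of $S$. There is a triangulation $S_h\le S$ such that, for every $x\in|S|$, the point $\lambda_{S_h}(x)$ is the unique minimizer of $\lambda\mapsto\sum_i\lambda_ih_i$ on $\Lambda_S(x)$. If $S$ is a regular subdivision of $A$, then so is $S_h$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a maximal cone containing $x$. By linear programming duality, there is a linear function $\ell$ with $\ell(a_i)\le h_i$ on $V_\sigma$ such that the minimizers are the points of $\Lambda_S(x)$ supported on $\{i\in V_\sigma\mid\ell(a_i)=h_i\}$. This set is linearly independent. Hence the minimizer is unique, and it is the coefficient vector of $x$ in the triangulation of $V_\sigma$ induced by $h$. Since $\Lambda_S(x)$ does not depend on $\sigma$, these triangulations agree on common faces and together form $S_h$.

Suppose that $h'$ induces $S$, and let $\ell'$ be the linear function cutting out the cell $V_\sigma$. For $\ell$ as above and small $\varepsilon>0$, we have $(\ell'+\varepsilon\ell)(a_i)\le h'_i+\varepsilon h_i$ for all $i\in[n]$, with equality exactly when $i\in V_\sigma$ and $\ell(a_i)=h_i$. Thus $h'+\varepsilon h$ induces $S_h$.
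\end{proof}

\subsection{Topology of posets}

Topological statements about a finite poset refer to its order complex. The empty poset is the sphere $\mathbb S^{-1}$ and is not contractible. An \emph{ideal} is a downward closed subset. We use the following standard facts; see \cite[\S10]{Bj95}.

\begin{enumerate}[label=(P\arabic*)]
\item A poset with a greatest element is contractible. So is a union of two contractible ideals whose intersection is contractible.
\item (Nerve theorem.) If a poset is covered by ideals all of whose nonempty intersections are contractible, then it is homotopy equivalent to the nerve of the cover.
\item (Quillen's fiber lemma.) An inclusion of posets $Q\subseteq P$ is a homotopy equivalence if $Q\cap P_{\le x}$ is contractible for every $x\in P$.
\item (Gluing lemma.) Let $Q\subseteq P$, and let $x\in Q$ be maximal in $P$. If the inclusions $Q\setminus\{x\}\subseteq P\setminus\{x\}$ and $Q_{<x}\subseteq P_{<x}$ are homotopy equivalences, then so is $Q\subseteq P$. Indeed, $P$ is the mapping cone of $P_{<x}\to P\setminus\{x\}$, and likewise for $Q$.
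\end{enumerate}

\section{The partition into Boolean intervals}\label{sec:merging}

In this section, we assign a highest triangulation to each pointed subdivision and describe the fibers of this assignment.

\subsection{Heights near the unit sphere}

\begin{lemma}\label{lem:heights}
There is a generic $w\in\R^n_{>0}$ with the following property. For every $i$ with $a_i\neq0$, some linear function $\ell_i$ satisfies
\begin{equation}\label{eq:separation}
\ell_i(a_i)=w_i,\qquad \ell_i(a_j)<w_j\quad\text{whenever }a_j\notin\R_{>0}\,a_i.
\end{equation}
\end{lemma}

\begin{proof}
Start with $w_i=\|a_i\|$ for $a_i\ne0$ and $w_i=1$ for $a_i=0$, and put $\ell_i(x)=w_i\langle a_i,x\rangle/\|a_i\|^2$. The inequalities in \eqref{eq:separation} follow from the Cauchy--Schwarz inequality. They are strict and finite in number, so they survive a small generic perturbation of $w$, with $\ell_i$ given by the same formula.
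\end{proof}

We fix such a vector $w$ from now on. Being positive, it is admissible on every set of indices. Every height vector is admissible on the cells of a pointed subdivision. Lemma~\ref{lem:refinement} therefore gives triangulations
\[
S^-:=S_w\quad\text{for every }S,\qquad\qquad S^+:=S_{-w}\quad\text{for pointed }S.
\]

For a triangulation $T$, let $g_T\colon|T|\to\R$ be the function that is linear on each cone and satisfies $g_T(a_i)=w_i$ for $i\in V(T)$. Equivalently, $g_T(x)=\sum_i\lambda_T(x)_i\,w_i$.

\begin{definition}\label{def:descent}
Let $\tau=\sigma\cap\sigma'$ be a wall of $T$, and let $m,m'$ be the linear functions that agree with $g_T$ on $\sigma,\sigma'$. The wall is \emph{concave} if $g_T=\min(m,m')$ on $\sigma\cup\sigma'$, and \emph{convex} if $g_T=\max(m,m')$ there. An index $i\notin V(T)$ with $a_i\in|T|$ is \emph{low} if $w_i<g_T(a_i)$, and \emph{high} if $w_i>g_T(a_i)$. The \emph{descent set} $\Des(T)$ consists of the concave walls and the low indices.
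\end{definition}

By genericity, $m\ne m'$ and $w_i\ne g_T(a_i)$, so exactly one alternative holds in each case. The index of a zero vector is always high.

For $T\le S$, let $D_T(S)$ be the union of $V(S)\setminus V(T)$ with the set of walls of $T$ that meet the interior of a maximal cone of $S$. These are the walls whose two adjacent maximal cones lie in the same cone of $S$.

We will often use the following local criterion. If $P\subseteq|T|$ is a three-dimensional convex cone and all walls of $T$ meeting its interior are concave, then $g_T$ is concave on $P$, and likewise with ``convex''. To see this, restrict $g_T$ to segments in the interior of $P$ that avoid the rays of $T$ and cross the walls transversally, and use continuity.

\begin{lemma}\label{lem:extremes}
Let $T\le S$ be a triangulation.
\begin{enumerate}
\item We have $T=S^-$ if and only if $D_T(S)\cap\Des(T)=\emptyset$.
\item If $S$ is pointed, then $g_T\le g_{S^+}$, and
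\[
T=S^+\iff g_T=g_{S^+}\iff D_T(S)\subseteq\Des(T).
\]
\item If $S$ is pointed and is not a triangulation, then $S^-\ne S^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin with (ii). The number $g_{S^+}(x)$ is the maximum of $\sum_i\lambda_iw_i$ on $\Lambda_S(x)$, and it is attained only at $\lambda_{S^+}(x)$. Since $\lambda_T(x)\in\Lambda_S(x)$, this gives the inequality and the first equivalence.

The description as a maximum shows that $g_{S^+}$ is concave on every cone of $S$ and that $g_{S^+}(a_i)\ge w_i$ for $i\in V(S)$. Hence $T=S^+$ implies $D_T(S)\subseteq\Des(T)$. Conversely, this inclusion makes $g_T$ concave on every cone of $S$, with $g_T(a_i)\ge w_i$ on $V(S)$. For $\lambda\in\Lambda_S(x)$, homogeneity then gives
\[
g_T(x)\ge\sum_i\lambda_ig_T(a_i)\ge\sum_i\lambda_iw_i,
\]
so $g_T\ge g_{S^+}$.

Part (i) is proved in the same way with all inequalities reversed. For (iii), suppose that $T=S^-=S^+$. Then $D_T(S)=\emptyset$ by (i) and (ii), which means $S=T$.
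\end{proof}

\subsection{Erasing concave walls}

\begin{prop}\label{prop:merging}
Let $T$ be a triangulation and $D$ a set of concave walls of $T$. Consider the equivalence relation on the maximal cones of $T$ generated by adjacency across walls in $D$, and let $P$ be the union of an equivalence class $\mathcal C$. Then $P$ is a strongly convex cone. Its rays are all the rays of the members of $\mathcal C$, and its facets are those facets of the members of $\mathcal C$ that are not in $D$.
\end{prop}

\begin{proof}
We build $P$ one cone at a time. Suppose that $Q$ is a union of $k$ members of $\mathcal C$ with the following properties:
\begin{enumerate}[label=(\alph*)]
\item $Q$ is a strongly convex cone with $k+2$ rays, and these are all the rays of the $k$ members;
\item the facets of $Q$ are cones of $T$, and the remaining facets of the $k$ members are $k-1$ walls in $D$, each shared by two of these members.
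\end{enumerate}
A single member of $\mathcal C$ has these properties, and (b) implies that $g_T$ is concave on $Q$. If no facet of $Q$ lies in $D$, then $Q=P$ and we are done. Otherwise, let $\tau=\cone(u,v)\in D$ be a facet of $Q$, and let $\sigma=\cone(u,v,c)$ be the maximal cone of $T$ on its other side. Here and below, rays of $T$ are represented by their generators $a_i$ with $i\in V(T)$. It suffices to show that $Q\cup\sigma$ again satisfies (a) and (b).

Let $f$ be an inner normal of $Q$ along $\tau$, so that $f(c)<0$. Let $f_u$ and $f_v$ be inner normals along the other facets of $Q$ through $u$ and $v$, respectively.

\emph{Step 1: $f_u(c)>0$ and $f_v(c)>0$.} Let $\cone(u,u')$ be the facet with normal $f_u$. The vectors $u,v,u'$ form a basis, so we may write $c=\alpha u+\beta v+\gamma u'$. Since $f(c)=\gamma f(u')$, we have $\gamma<0$. Since $f_u(c)=\beta f_u(v)$, we have to show that $\beta>0$.

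Let $m$ be the linear function that agrees with $g_T$ on $\sigma$, and $m'$ the one that agrees with $g_T$ on the maximal cone of $T$ in $Q$ having $\tau$ as a facet. Concavity of $g_T$ on $Q$ gives $m'\ge g_T$ on $Q$. Concavity of the wall $\tau$ gives $m\ge m'$ on the half-space $\{f\ge0\}$. Therefore $m\ge g_T$ on $Q\cup\sigma$, with equality at $u$. Let $\ell$ be the linear function attached to $u$ in \eqref{eq:separation}. Then $m-\ell$ vanishes at $u$ and is positive at $c$, $v$ and $u'$. Applying $m-\ell$ to the relation
\[
\alpha u=c-\beta v-\gamma u'
\]
shows that $\beta>0$. The proof for $f_v$ is symmetric.

\emph{Step 2: $f'(c)>0$ for every other inner facet normal $f'$ of $Q$.} The normals $f_u,f,f_v$ span three consecutive rays of the dual cone of $Q$, so they are linearly independent. Define $z$ by $f_u(z)=f_v(z)=0$ and $f(z)=-1$. Up to positive scalars, $(u,v,z)$ is the basis dual to $(f_v,f_u,-f)$. By Step 1, $c$ is a combination of $u,v,z$ with positive coefficients.

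The dual cone of $Q$ is the cone over a convex polygon. In that polygon, the chord joining $f_u$ and $f_v$ strictly separates $f$ from all remaining vertices. Thus $f'(z)>0$. Since also $f'(u),f'(v)\ge0$, we get $f'(c)>0$.

\emph{Step 3: conclusion.} Add $\varepsilon f$ to the sum of all the other inner facet normals of $Q$. For small $\varepsilon>0$, this linear function is positive on $Q\setminus\{0\}$ and at $c$. In the affine plane where it equals $1$, the cone $Q$ becomes a convex polygon, and the ray through $c$ becomes a point that lies strictly beyond the edge given by $\tau$ and strictly beneath all other edges. The convex hull of the polygon and the point is therefore the union of the polygon and the triangle given by $\sigma$. It keeps all the old vertices and gains one more. Hence $Q\cup\sigma$ satisfies (a) and (b).
\end{proof}

\begin{remark}
Step 1 is where the dimension matters. Convexity has to be tested along cones of codimension two. In $\R^3$ these are rays, and \eqref{eq:separation} controls all possible rays at once.
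\end{remark}

For a triangulation $T$, let $F(T)$ denote the poset of pointed subdivisions $S$ with $S^+=T$.

\begin{corollary}\label{cor:boolean}
The map $S\mapsto D_T(S)$ is an isomorphism from $F(T)$ to the lattice of subsets of $\Des(T)$. Write $D\mapsto T[D]$ for its inverse.
\begin{enumerate}
\item The subdivision $T[D]$ has the same rays as $T$, and $d(T[D])=|D|$.
\item A subdivision refines both $T[D]$ and $T[D']$ if and only if it refines $T[D\cap D']$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:extremes}, $F(T)$ consists of the pointed subdivisions $S\ge T$ with $D_T(S)\subseteq\Des(T)$. If a three-dimensional convex cone is a union of cones of $T$, then a generic segment joins any two maximal cones of $T$ inside it through walls that meet its interior. Hence $S$ is determined by $D_T(S)$, and for $S,S'\ge T$ we have
\begin{equation}\label{eq:order}
S\le S'\iff D_T(S)\subseteq D_T(S').
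\end{equation}

Now let $D\subseteq\Des(T)$, and apply Proposition~\ref{prop:merging} to the walls in $D$. Two distinct cones $P,P'$ obtained in this way meet in a union of cones of $T$, each of which is a proper face of both. The intersection is convex, so it equals the one among these faces that contains a relative interior point of $P\cap P'$. The cones $P$ and their faces therefore form a fan with the same rays as $T$. Let $V$ be the union of $V(T)$ and the set of indices in $D$. Low indices belong to nonzero vectors, so we obtain a pointed subdivision $T[D]\ge T$ with $D_T(T[D])=D$. A cone $P$ with $k+2$ rays contains $k-1$ walls of $D$, and $|V(T)|$ is the number of rays. This proves the first assertion and (i).

For (ii), let $R$ refine $T[D]$ and $T[D']$. A maximal cone of $R$ lies in $P\cap P'$ for maximal cones $P$ of $T[D]$ and $P'$ of $T[D']$. This intersection is a three-dimensional convex union of cones of $T$, and every wall of $T$ meeting its interior is in $D\cap D'$. It thus lies in a cone of $T[D\cap D']$. The condition on indices and the converse are immediate.
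\end{proof}

\section{The contractibility criterion}\label{sec:criterion}

We now assemble the intervals $F(T)$ in order of height.

\begin{definition}\label{def:saturated}
A nonempty set $\I$ of pointed subdivisions with a common support is \emph{saturated} if the following hold.
\begin{enumerate}[label=(S\arabic*)]
\item Every refinement of a member of $\I$ lies in $\I$.
\item For every triangulation $T\in\I$, the set $\I\cap F(T)$ has a greatest element $T^{\I}$.
\item At most one triangulation $T\in\I$ satisfies $T^{\I}=T$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:saturated}
For every subdivision $S$, the poset $\I=\Omega^{\pt}_{\le S}$ is saturated.
\end{lemma}

\begin{proof}
It contains $S^-$ and satisfies (S1). For a triangulation $T\le S$, Corollary~\ref{cor:boolean} and \eqref{eq:order} give (S2) with $T^{\I}=T[D_T(S)\cap\Des(T)]$. By Lemma~\ref{lem:extremes}(i), this equals $T$ only for $T=S^-$.
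\end{proof}

\begin{theorem}\label{thm:criterion}
Every saturated set is contractible. Moreover, if $S$ is pointed and is not a triangulation, then
\[
L_S:=\{R\le S\mid R\not\ge S^+\}
\]
is contractible.
\end{theorem}

\begin{proof}
Fix a support $W$. List the triangulations with support $W$ as $T_1,\dots,T_N$ so that the integrals of $g_{T_j}$ over the intersection of $W$ with the unit ball are weakly increasing. By Lemma~\ref{lem:extremes}(ii), $S^+$ comes last among the triangulations refining a pointed subdivision $S$. For a saturated set $\I$ with support $W$, it follows that
\[
\I_k:=\bigl\{S\in\I\bigm|S^+\in\{T_1,\dots,T_k\}\bigr\}
\]
is an ideal. We prove by induction on $k$, for all such $\I$ simultaneously, that $\I_k$ is empty or contractible. The case $k=0$ is trivial. If $T_k\notin\I$, then $\I_k=\I_{k-1}$ by (S1). So let $T_k\in\I$ and put $M:=T_k^{\I}$.

\emph{Case I: $M\ne T_k$.} By (S1) and (S2),
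\[
\I_k=\I_{k-1}\cup\Omega_{\le M},\qquad \I_{k-1}\cap\Omega_{\le M}=(\Omega_{\le M})_{k-1}.
\]
The intersection contains $M^-$ by Lemma~\ref{lem:extremes}(iii), and $\Omega_{\le M}$ is saturated by Lemma~\ref{lem:saturated}. By induction, both the intersection and $\I_{k-1}$ are contractible. Hence so is $\I_k$, by (P1).

\emph{Case II: $M=T_k$.} Let $T$ be the first triangulation of $\I$ in the list. Then $T^{\I}=T$, since otherwise $(T^{\I})^-$ would be an earlier one. By (S3) we have $T=T_k$, and so $\I_k=\{T_k\}$.

This completes the induction, and $k=N$ gives the first assertion.

For the second, let $S^+=T_k$. A refinement $R$ of $S$ satisfies $R^+=T_k$ if and only if $R\ge T_k$, because $T_k$ is the last triangulation refining $S$. Thus $L_S=(\Omega_{\le S})_{k-1}$, which is nonempty as it contains $S^-$.
\end{proof}

\section{The generalized Baues problem in rank three}\label{sec:baues}

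\subsection{Proper refinements of a subdivision}

\begin{theorem}\label{thm:intervals}
Let $S$ be a subdivision. If $S$ is pointed, then $\Omega_{<S}$ is homotopy equivalent to $\mathbb S^{d(S)-1}$. Otherwise $\Omega_{<S}$ is contractible.
\end{theorem}

\begin{proof}
Suppose first that $S$ is not pointed, so that $\Omega^{\pt}_{\le S}\subseteq\Omega_{<S}$. For every $R\le S$, the poset $\Omega^{\pt}_{\le R}$ is contractible by Lemma~\ref{lem:saturated} and Theorem~\ref{thm:criterion}. By (P3) the inclusion is a homotopy equivalence, and its source is contractible.

Now let $S$ be pointed, and write $S=T[D]$ with $T=S^+$ and $|D|=d(S)$. If $D=\emptyset$, then $\Omega_{<S}$ is empty, as claimed. Otherwise, note that $T\le R\le S$ implies $R^+=T$, since $g_T\le g_{R^+}\le g_{S^+}$. Hence $\Omega_{<S}$ is covered by the $|D|+1$ ideals
\[
L_S\qquad\text{and}\qquad\Omega_{\le T[D\setminus\{\delta\}]}\quad(\delta\in D).
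\]
For $\emptyset\ne J\subseteq D$, the ideals indexed by $\delta\in J$ intersect in $\Omega_{\le T[D\setminus J]}$, by Corollary~\ref{cor:boolean}(ii). This poset has a greatest element. Its intersection with $L_S$ is $L_{T[D\setminus J]}$, which is empty for $J=D$ and contractible for $J\ne D$ by Theorem~\ref{thm:criterion}. The ideal $L_S$ is contractible as well. The nerve of the cover is therefore the boundary of a simplex with $|D|+1$ vertices, and (P2) applies.
\end{proof}

\subsection{Comparison with regular subdivisions}

\begin{theorem}\label{thm:baues}
For every vector configuration $A$ of rank three, $\Omega^{\reg}_{<\one}$ is a strong deformation retract of $\Omega_{<\one}$. Both posets are homotopy equivalent to $\mathbb S^{n-4}$ if $A$ is acyclic, and both are contractible otherwise.
\end{theorem}

\begin{proof}
Since we are dealing with a subcomplex, it suffices to show that the inclusion is a homotopy equivalence and to identify the homotopy type.

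\emph{The non-acyclic case.} By Theorem~\ref{thm:intervals}, $\Omega_{<\one}$ is contractible. Let $C$ be the cone of admissible heights modulo linear functions. By Theorem~\ref{thm:secondary}, the order complex of $\Omega^{\reg}_{<\one}$ is homeomorphic to the space $(C\setminus\{0\})/\R_{>0}$. As $A$ is not acyclic, there is a nonzero relation $\sum_i\mu_ia_i=0$ with all $\mu_i\ge0$. Every admissible $h$ satisfies $\sum_i\mu_ih_i\ge0$, so $w\in C$ and $-w\notin C$. The straight-line homotopy to $w$ therefore stays in $C\setminus\{0\}$, and $\Omega^{\reg}_{<\one}$ is contractible too.

\emph{The acyclic case.} Here $\one$ is pointed and $d(\one)=n-3$, so Theorem~\ref{thm:intervals} gives the homotopy type. Put $T:=\one^+$. By Corollary~\ref{cor:boolean}, exactly $2^{n-3}$ subdivisions lie above $T$. By Lemma~\ref{lem:refinement}, $T$ is a vertex of the secondary polytope, and a vertex of a polytope of dimension $n-3$ lies in at least $2^{n-3}$ faces. Hence every subdivision $S\ge T$ is regular.

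We show by induction on $S\ge T$ that $\Omega^{\reg}_{<S}\subseteq\Omega_{<S}$ is a homotopy equivalence; the case $S=\one$ is the theorem. For $S=T$ both posets are empty, so let $S>T$.

The poset $L_S$ is contractible by Theorem~\ref{thm:criterion}. The face of the secondary polytope corresponding to $S$ is a polytope of positive dimension, and $L_S^{\reg}$ is the poset of its nonempty faces that miss the vertex $T$. These are the faces of the facets that miss $T$, and those facets form a ball, being a proper initial segment of a line shelling \cite[Lecture 8]{Zie}. Thus $L_S^{\reg}\subseteq L_S$ is a homotopy equivalence.

To obtain $\Omega^{\reg}_{<S}\subseteq\Omega_{<S}$, add to both sides the subdivisions $R$ with $T\le R<S$, one at a time and in an order compatible with refinement. When $R$ is added, it is maximal, and the elements below it on the two sides form $\Omega^{\reg}_{<R}$ and $\Omega_{<R}$. By the inductive hypothesis and (P4), the inclusion remains a homotopy equivalence at every step.
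\end{proof}

\section{Applications to toric threefolds}\label{sec:toric}

Let $X_0=X_{\Sigma_0}$ be a complete toric threefold over a field, and let $A$ be the list of primitive generators of its rays. We denote by $\M(X_0)$ the poset of complete fans of strongly convex cones whose rays are exactly those of $\Sigma_0$, ordered by refinement. Its members describe the complete toric threefolds for which the identity of the torus extends to an isomorphism with $X_0$ in codimension one. We regard them as pointed subdivisions with $V=[n]$.

If $X_0$ is $\mathbb Q$-Gorenstein, let $\varphi_K$ be the function that is linear on the cones of $\Sigma_0$ and equals $1$ at every $a_i$. Let $\M_K(X_0)\subseteq\M(X_0)$ consist of the fans on whose cones $\varphi_K$ is linear. These are the $\mathbb Q$-Gorenstein members whose canonical divisor has the same pullback as $K_{X_0}$ to a common toric resolution, that is, the members $K$-equivalent to $X_0$.

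\subsection{The complex of small modifications}

\begin{theorem}\label{thm:toric}
The poset $\M(X_0)$ is the face poset of a contractible regular CW complex. The cell of $\Sigma$ is a product of associahedra, of total dimension $\sum_{\sigma\in\Sigma(3)}(|\sigma(1)|-3)$. If $X_0$ is $\mathbb Q$-Gorenstein, then $\M_K(X_0)$ is a contractible subcomplex.
\end{theorem}

\begin{proof}
To refine $\Sigma$ without new rays is to choose a set of non-crossing diagonals in the cross-section of each maximal cone, and these choices are independent. So $\Omega_{\le\Sigma}$ is the poset of nonempty faces of a product of associahedra of the stated dimension. A finite poset in which the elements strictly below any given one have a sphere as their order complex is the face poset of a regular CW complex \cite{Bj84}. It remains to prove contractibility.

Let $\varphi$ be either $0$ or $\varphi_K$, and let $\I$ be the set of fans in $\M(X_0)$ on whose cones $\varphi$ is linear. By Theorem~\ref{thm:criterion}, it suffices to check that $\I$ is saturated. It contains $\Sigma_0$, and (S1) is clear.

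Let $T\in\I$ be a triangulation, and call a wall of $T$ \emph{flat} if $\varphi$ is given by the same linear function on both adjacent maximal cones. There are no low indices, since $V(T)=[n]$. By Corollary~\ref{cor:boolean}(i), $T[D]$ lies in $\I$ exactly when all walls in $D$ are flat. This proves (S2), and shows that $T^{\I}=T$ if and only if every flat wall of $T$ is convex.

Suppose that $T$ and $T'$ both have this property, and let $\sigma$ be a maximal cone of $T'$. As $\varphi$ is linear on $\sigma$, every wall of $T$ meeting the interior of $\sigma$ is flat, hence convex. So $g_T$ is convex on $\sigma$. It agrees on the rays of $\sigma$ with the linear function $g_{T'}|_\sigma$, whence $g_T\le g_{T'}$ on $\sigma$. By symmetry $g_T=g_{T'}$. Since $g_T$ bends along every wall of $T$, no such wall meets the interior of a maximal cone of $T'$. Thus $T'\le T$, and so $T'=T$. This proves (S3).
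\end{proof}

The vertices of this complex are the $\mathbb Q$-factorial members of $\M(X_0)$. An edge is a fan whose only non-simplicial cone is quadrilateral, and its endpoints are related by the flip, flop or anti-flip that exchanges the two diagonals. A two-dimensional cell is either a \emph{square}, given by two quadrilateral cones, or a \emph{pentagon}, given by one pentagonal cone.

\begin{corollary}\label{cor:relations}
Any two $\mathbb Q$-factorial members of $\M(X_0)$ are joined by a sequence of toric flips, flops and anti-flips. Any two such sequences with the same endpoints differ by insertions and deletions of backtracks and of boundaries of squares and pentagons. If $X_0$ is $\mathbb Q$-Gorenstein, the same holds for sequences of flops in $\M_K(X_0)$.
\end{corollary}

\begin{proof}
The $2$-skeleton of a contractible CW complex is connected and simply connected.
\end{proof}

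The first sentence of the corollary recovers the connectivity theorem of \cite{Proj}.

\begin{example}\label{ex:oda}
Put $v_0=-e_1-e_2-e_3$ and $v_i=v_0+e_i$ for $i=1,2,3$. Let $\Sigma$ be the complete fan with maximal cones $\cone(e_1,e_2,e_3)$, $\cone(v_0,v_i,v_j)$ and $\cone(e_i,e_j,v_i,v_j)$ for $1\le i<j\le3$. It has three quadrilateral cones, so its cell is a cube. Six vertices of the cube are the blow-ups of $\mathbb P^3$ along three concurrent invariant lines, taken in the six possible orders. The other two are the non-projective threefolds of Miyake and Oda \cite{Oda}.

The six projective vertices form a closed hexagon of flops. For any function $g$, the numbers
\[
\delta_{ij}=g(e_i)+g(v_j)-g(e_j)-g(v_i)
\]
satisfy $\delta_{12}+\delta_{23}+\delta_{31}=0$. A support function that is linear on two of the quadrilaterals is therefore linear on the third, so none of the square faces of the cube is projective. Nevertheless, the hexagon is the boundary of the union of the three squares around either non-projective vertex.
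\end{example}

\subsection{Smooth threefolds and Atiyah flops}

In the smooth case the pentagons disappear from $\M_K(X_0)$. For planar point sets, the effect of excluding empty pentagons on the flip graph was studied by Eppstein \cite{Epp}.

\begin{corollary}\label{cor:cat0}
Let $X_0$ be a smooth complete toric threefold. Then $\M_K(X_0)$ is a $\mathrm{CAT}(0)$ cube complex. Its vertices are smooth, and its edges are Atiyah flops.
\end{corollary}

\begin{proof}
Since $X_0$ is smooth, $\varphi_K$ takes integer values on the lattice, and the only lattice points where it equals $1$ are the $a_i$. Let $\sigma$ be a maximal cone of a member of $\M_K(X_0)$. Then $\varphi_K|_\sigma$ is an integral linear form, and $\sigma\cap\{\varphi_K=1\}$ is a lattice polygon whose only lattice points are its vertices. No two vertices are congruent modulo $2$, since their midpoint would be a lattice point. So there are at most four vertices, and any three of them span a unimodular triangle. Hence $\sigma$ is smooth or is the cone over a unit square. This proves that the cells are cubes and gives the statements about vertices and edges.

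A set of edges at a vertex $T$ spans a cube, necessarily unique, if and only if no two of the corresponding quadrilaterals share a maximal cone of $T$. This is a condition on pairs, so the link of $T$ is a flag complex. By Gromov's criterion \cite[Theorem II.5.20]{BH} and the Cartan--Hadamard theorem, a simply connected finite cube complex with flag links is $\mathrm{CAT}(0)$. Simple connectivity follows from Theorem~\ref{thm:toric}.
\end{proof}

The poset $\Omega_{<\one}$ depends only on the oriented matroid of $A$, whereas our heights require a realization by vectors.

\begin{question}
Does Theorem~\ref{thm:intervals} hold for subdivisions of non-realizable oriented matroids of rank three?
\end{question}

\end{document}
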